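\documentclass{amsart}
\usepackage{amssymb,amsthm}
\usepackage{esint}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\bu}{\mathbf u}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}

\begin{document}

\title[Flat interfaces in competing systems]{Uniform smoothness of flat interfaces in strongly competing systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that flat interfaces between the components of the phase separation system
$$\triangle u_i=\beta\, u_i\sum_{j\ne i}u_j^2$$
are bounded in $C^m$ for every $m$, uniformly as $\beta\to\infty$. This confirms a conjecture of K. Wang \cite{W2} and answers a question of Soave and Zilio \cite{SZ2}. The first half of the proof carries over to systems the improvement of flatness that Savin and Zhang \cite{SaZ} developed for unbounded minimizers of the Allen-Cahn energy.
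\end{abstract}

\maketitle

\section{Introduction}

Segregation in a mixture of Bose-Einstein condensates is described by positive densities $\bu=(u_1,\dots,u_N)$ which repel each other through a large coupling constant $\beta$. Up to lower order terms they solve
\begin{equation}\label{model}
\triangle u_i=\beta\, u_i\sum_{j\ne i}u_j^2\qquad\mbox{in a domain }\Omega\subset\R^n,\quad n\ge2.
\end{equation}
The same system is used to approximate optimal partitions and harmonic maps into singular spaces. Uniform H\"older estimates go back to Caffarelli-Lin \cite{CL} and Noris-Tavares-Terracini-Verzini \cite{NTTV}, and the uniform Lipschitz estimate is due to Soave-Zilio \cite{SZ1}. As a result, bounded solutions $\bu_\beta$ converge along subsequences to a segregated configuration,
$$\bu_\beta\to\bu_\infty\quad\mbox{locally uniformly},\qquad u_{i,\infty}\,u_{j,\infty}\equiv0\quad\mbox{for }i\ne j.$$

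If $\bu_\infty\not\equiv0$, then the free boundary $\{\bu_\infty=0\}$ consists of {\it regular points} outside a closed set of dimension at most $n-2$, see \cite{CL,TT,DWZ}. Near a regular point only two components survive, say the first two, and their difference is a harmonic function with nonzero gradient.

For finite $\beta$ there is no free boundary. Its place is taken by the {\it interface}, the set where the two largest components are equal. Near a regular point this is
$$\Gamma_\beta=\{u_{1,\beta}=u_{2,\beta}\},$$
and it sits in the middle of a transition layer of width $\beta^{-1/4}$. A basic problem is to decide whether the interfaces inherit the regularity of their limit. Soave and Zilio \cite{SZ2} proved that they are uniformly Reifenberg flat, and asked if they are uniformly $C^{1,\alpha}$. To our knowledge the strongest result so far is the following theorem of K. Wang.

\begin{thm}[\cite{W2}]\label{Wang}
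Let $\bu_\beta$ be solutions of \eqref{model} which converge locally uniformly to $\bu_\infty$ as $\beta\to\infty$, and let $x_0$ be a regular point. In a fixed neighborhood of $x_0$ the interfaces $\Gamma_\beta$ are uniformly Lipschitz graphs, and they converge uniformly to the free boundary.
\end{thm}

In the same paper Wang conjectured that these graphs are uniformly bounded in $C^{m,\alpha}$ for every $m\ge1$, and he noted that his method does not reach $C^{1,\alpha}$. We prove this conjecture.

\begin{thm}\label{Main}
Under the hypotheses of Theorem \ref{Wang}, there is a neighborhood of $x_0$ in which, for large $\beta$, the graphs $\Gamma_\beta$ are uniformly bounded in $C^m$ for every $m$. They converge to the free boundary in every $C^m$ norm.
\end{thm}

Theorem \ref{Main} is deduced from an estimate for a single solution, in which the limit plays no role. We write $x=(x',x_n)$ and $\cC_r=B_r'\times(-r,r)$, where $B_r'$ is the ball of $\R^{n-1}$.

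\begin{thm}\label{Main2}
There is $\delta_0(n,N)>0$ such that if $\bu$ solves \eqref{model} and
$$|u_1-x_n^+|+|u_2-x_n^-|+\sum_{j\ge3}u_j\le\delta\quad\mbox{in }B_1,\qquad\beta^{-1/4}\le\delta\le\delta_0,$$
then $\{u_1=u_2\}\cap\cC_{1/8}$ is the graph of a function $\gamma(x')$ with
$$\|\gamma\|_{C^m(B'_{1/8})}\le C(m,n,N)\,\delta\qquad\mbox{for all }m.$$
\end{thm}

No minimality or stability is assumed. Both theorems will be proved for systems with smooth reaction terms, such as the Gross-Pitaevskii system, and with coupling coefficients that need not be symmetric, see Theorems \ref{GT} and \ref{GC}.

The difficulty is that $\Gamma_\beta$ is more regular than the function that defines it. Indeed, $u_{1,\beta}-u_{2,\beta}$ is in general not bounded in any $C^{1,\alpha}$, see \cite{SZ2}, because its gradient changes by a fixed amount across the layer. Also, the one-dimensional solutions are unbounded and come with an arbitrary slope, so the position of the layer is coupled to its slope and to the solution far from it.

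The same features appear in the work of Savin and Zhang \cite{SaZ} on the Allen-Cahn energy with a compactly supported potential. Their idea is that a solution of linear growth behaves at large scales like a harmonic function, and that this can be propagated down to the scale of the layer. They bend one-dimensional solutions of nearby slopes into barriers, which exclude a corner $\eta|x_n|$ in the linearized problem. In the system we use that the pair $(u_1,-u_2)$ is cooperative. Multiplying the two components of the profile by different constants produces such a corner, and leaves enough room to bend the profile and to absorb the other components. The resulting improvement of flatness uses no monotonicity formula. For \eqref{model} an $L^2$ version was obtained in \cite{W1,W2} from the variational structure, and we iterate and blow up in the same way as \cite{W2}.

The higher regularity is the new step. As in \cite{SaZ} we compose the solution with the inverse of the one-dimensional profile, and we then take the resulting function as an independent variable. This is a partial hodograph transform in the spirit of \cite{KNS}. It turns the singularly perturbed energy into one whose integrand is smooth uniformly in $\beta$, except for a rough dependence on the normal variable, as for the laminates of \cite{CKV}. The stability of the profile, known from \cite{BLWZ}, becomes a coercivity estimate that is uniform in $\beta$. Tangential derivatives of every order are then controlled by energy estimates.

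We mention some related work. For the Allen-Cahn equation, uniform $C^{1,\alpha}$ and $C^{2,\alpha}$ estimates for level sets can be found in \cite{CC,WW}. The compactness approach to improvement of flatness comes from \cite{Sa,D}. Particular solutions of two-component systems with a prescribed limiting interface were constructed in \cite{CS,KPV}, and the linearization at approximate solutions of this kind was studied in \cite{So}.

Section 2 contains the general statement, the one-dimensional solutions and the barriers. In Section 3 we prove the improvement of flatness and show that a flat solution is close to the one-dimensional profile at every point. The tangential estimates are obtained in Section 4, and the convergence of the interfaces in Section 5.

\section{Preliminaries}

We work with classical solutions $\bu=(u_1,\dots,u_N)$, $N\ge2$, of
\begin{equation}\label{sys}
\triangle u_i=\beta\,u_i\sum_{j\ne i}a_{ij}u_j^2+g_i(x,\bu)\,u_i,\qquad u_i\ge0,
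\end{equation}
where $g=(g_1,\dots,g_N)$ is smooth and the constants $a_{ij}$ satisfy
$$\Lambda^{-1}\le a_{ij}\le\Lambda,\qquad a_{12}=a_{21}=1.$$
The last condition is a normalization, achieved by replacing $u_1,u_2$ with $\sqrt{a_{21}}\,u_1$, $\sqrt{a_{12}}\,u_2$. For symmetric coefficients this does not change the set $\{u_1=u_2\}$. Throughout we write
$$u=u_1,\quad v=u_2,\quad w=\sum_{j\ge3}u_j,\quad h=u-v,\quad\Gamma=\{h=0\},\quad\eps=\beta^{-1/4}.$$
If $|g|\le g_0$, then
\begin{equation}\label{ineq}
\begin{gathered}
(\beta v^2-g_0)\,u\le\triangle u\le\big(\beta(v^2+\Lambda w^2)+g_0\big)\,u,\\
\triangle w\ge\big(\beta\Lambda^{-1}(u^2+v^2)-g_0\big)\,w,
\end{gathered}
\end{equation}
and the first line also holds with $u$ and $v$ exchanged.

For an affine function $\ell$ and a ball $B$ we set
$$F(\ell,B):=\sup_B\,\big(|u-\ell^+|+|v-\ell^-|+w\big).$$
We fix a sequence of constants $K_k$ with $K_0=1$. The $C^k$ norms are defined with the Euclidean norms of the derivatives, so they are invariant under rotations.

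\begin{defn}
A solution of \eqref{sys} in $B_1$ is {\it $\delta$-flat} if
$$F(x_n,B_1)\le\delta,\qquad\eps\le\delta,\qquad\|g\|_{C^k(B_1\times[0,2]^N)}\le K_k\,\delta\quad\mbox{for all }k\ge0.$$
\end{defn}

Constants that depend only on $n,N,\Lambda$ are called universal and are denoted by $c,C$. Constants written $C_m$ or $C_k$ may also depend on their index and on the sequence $(K_k)$. The next theorem contains Theorem \ref{Main2}.

\begin{thm}\label{GT}
There is a universal $\delta_0>0$ such that every $\delta$-flat solution with $\delta\le\delta_0$ has the following properties.

a) In $B_{9/20}$ we have $h_{x_n}\ge c$, $\ u+v\ge c\,\eps$ and $w\le Ce^{-c/\eps}$.

b) $\Gamma\cap\cC_{1/8}$ is the graph of a function $\gamma(x')$, and $\|\gamma\|_{C^m(B'_{1/8})}\le C_m\delta$ for all $m$.
\end{thm}

If $O$ is a rotation and $a,r>0$, then the rescaling
\begin{equation}\label{resc}
\hat\bu(x)=\frac{\bu(x_0+rOx)}{ar}
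\end{equation}
solves \eqref{sys} with
$$\hat\eps=\frac{\eps}{r\sqrt a},\qquad\hat g(x,\hat\bu)=r^2g(x_0+rOx,\,ar\hat\bu).$$
In particular the smallness of $g$ can always be achieved by a dilation.

We will often use the following standard fact, which is proved by comparison with $\sum_i\cosh(Lx_i)$. If $f\ge0$ and $\triangle f\ge L^2f$ in $B_r(x_0)$, then
\begin{equation}\label{decay}
f(x_0)\le2n\,e^{-Lr/\sqrt n}\sup_{B_r(x_0)}f.
\end{equation}

\medskip

{\bf One-dimensional solutions.}

The only results on the system needed for Theorem \ref{GT} are collected in the next statement. Part a) is due to Berestycki-Lin-Wei-Zhao. Part b) combines Wang's Liouville theorem with the uniqueness in one dimension proved by Berestycki-Terracini-Wang-Wei.

\begin{thm}[\cite{BLWZ,BTWW,W1}]\label{1D}
a) There is a positive solution of $U''=UV^2$, $V''=VU^2$ in $\R$ with
$$V(t)=U(-t),\qquad U'>0,\qquad U(-\infty)=0,\qquad U'(+\infty)=1.$$

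b) If $u,v>0$ solve $\triangle u=uv^2$, $\triangle v=vu^2$ in $\R^n$ and $u+v=O(1+|x|)$, then
$$(u,v)(x)=\lambda\,(U,V)(\lambda\,\nu\cdot x+t_0)$$
for some $\lambda>0$, $t_0\in\R$ and some unit vector $\nu$.
\end{thm}

Two more functions are needed to handle the components $u_j$ with $j\ge3$. We let $Y>0$ and $S$ be the solutions of
$$Y''=\Lambda^{-1}U^2Y,\qquad Y(0)=1,\quad Y(+\infty)=0,$$
$$S''=UY^2,\qquad S(-\infty)=S'(-\infty)=0.$$
Let $X$ stand for $V$ or $Y$. It is convex and decreasing. On $[0,\infty)$ we have $X''\ge c^2X$, and multiplying by $X'$ and integrating gives $|X'|\ge cX$. In particular $U$ decays exponentially at $-\infty$, and therefore $X'$ has a finite limit there. Thus
\begin{equation}\label{X}
\begin{gathered}
X\le Ce^{-ct}\quad\mbox{for }t\ge0,\qquad c(1+|t|)\le X\le C(1+|t|)\quad\mbox{for }t\le0,\\
X\le C(1+|t|)\,|X'|\quad\mbox{in }\R,
\end{gathered}
\end{equation}
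and $U$ satisfies the reflected inequalities. It follows that $S''\le CU''$ for $t\le0$, and that $S''$ and $U''$ decay exponentially at $+\infty$. Hence, with $H:=U-V$,
\begin{equation}\label{U}
0<S\le CU,\qquad S'>0,\qquad|U-t^+|+|V-t^-|\le C,\qquad c\le H'\le2.
\end{equation}
For each of these functions we use the notation $U_\eps(t)=\eps\,U(t/\eps)$. Then
$$U_\eps''=\beta U_\eps V_\eps^2,\quad V_\eps''=\beta V_\eps U_\eps^2,\quad Y_\eps''=\beta\Lambda^{-1}U_\eps^2Y_\eps,\quad S_\eps''=\beta U_\eps Y_\eps^2.$$

\medskip

{\bf Barriers.}

Let $B\subset B_{1/2}$ be a closed ball, and let
\begin{equation}\label{test}
\varphi=P+\eta|x_n|,\qquad\eta>0,\qquad\triangle P>0,\qquad|P_{x_n}-q|\le\eta/2\quad\mbox{in }B,
\end{equation}
where $P$ is a quadratic polynomial and $q\in\R$. For small $\delta$ and a parameter $\theta\in[0,\theta_0]$ we set
$$\lambda=\sqrt{1+q\delta},\qquad\lambda_\pm=\lambda(1\pm\eta\delta),\qquad d=\frac{x_n+\delta(P-\theta)}{\lambda},\qquad\psi=x_n+\delta(\varphi-\theta),$$
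and we define
$$\underline u=\lambda_+U_\eps(d)+2\Lambda\delta^2S_\eps(d),\qquad\overline v=\lambda_-V_\eps(d),\qquad\overline w=\delta\,Y_\eps(d).$$

\begin{lem}\label{bar}
If $\eps\le\delta^2$ and $\delta$ is small, then in $B$
\begin{equation}\label{b1}
\begin{gathered}
\triangle\underline u\ge\big(\beta(\overline v^2+\Lambda\overline w^2)+c\delta\big)\,\underline u,\\
\triangle\overline v\le(\beta\underline u^2-c\delta)\,\overline v,\qquad\triangle\overline w\le(\beta\Lambda^{-1}\underline u^2-c\delta)\,\overline w,
\end{gathered}
\end{equation}
and
\begin{equation}\label{b2}
\lambda_\pm d^\pm=\psi^\pm+O(\delta^2),\qquad\underline u=\psi^++O(\delta^2),\qquad\overline v=\psi^-+O(\delta^2).
\end{equation}
Here the constants and the required smallness of $\delta$ depend also on $P,\eta,\theta_0$.
\end{lem}

\begin{proof}
We have $|\nabla d|=\lambda\big(1+\delta(P_{x_n}-q)+O(\delta^2)\big)$, so in $B$
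$$\lambda_-^2+\tfrac12\eta\delta\le|\nabla d|^2\le\lambda_+^2,\qquad\triangle d\ge c\delta,\qquad|d|\le1.$$
By \eqref{X}, on $[-1,1]$ we have $U_\eps'\ge cU_\eps$, $V_\eps'\le-cV_\eps$ and $Y_\eps'\le-cY_\eps$. By \eqref{U},
$$|\nabla d|\,U_\eps(d)\le\underline u\le(1+C\delta^2)\lambda_+U_\eps(d).$$
The lower bound for $\underline u$ gives the inequalities for $\overline v$ and $\overline w$ in \eqref{b1}. Since $S'>0$, we also have
$$\triangle\underline u\ge\beta U_\eps|\nabla d|^2\big(\lambda_+V_\eps^2+2\Lambda\delta^2Y_\eps^2\big)+c\delta\,U_\eps.$$
The first inequality in \eqref{b1} now follows from the upper bound for $\underline u$, because
$$|\nabla d|^2\ge(1+C\delta^2)\lambda_-^2,\qquad2|\nabla d|^2\ge(1+C\delta^2)\lambda_+.$$
Finally,
$$\lambda_+d^+-\lambda_-d^-=\lambda d+\eta\delta\lambda|d|=\psi+O(\delta^2).$$
We take positive and negative parts, and use \eqref{U} and $\eps\le\delta^2$ to obtain \eqref{b2}.
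\end{proof}

\section{Flat solutions}

This section contains the proof of Theorem \ref{GT} part a). The derivatives of $g$ are not used. We begin with solutions in $B_1$ which satisfy
\begin{equation}\label{flat}
F(x_n,B_1)\le\delta,\qquad\eps\le\delta^2,\qquad|g|\le\delta^2.
\end{equation}
For such a solution we set
$$\mu:=\eps^6,\qquad\tilde h:=\frac{h-x_n}{\delta},$$
and we note that $\beta\mu\le\delta^4$ and $|\tilde h|\le1$.

\subsection{Segregation and comparison}

First we show that at each point all components but one are much smaller than $\delta$. Part b) below is a version of the clean-up argument of \cite{CL}.

\begin{lem}[Segregation]\label{seg}
Let $\tau\in(0,1]$. If \eqref{flat} holds with $\delta$ small, depending on $\tau$, then

a) if $u\ge\tau\delta$ in a ball $B_{\tau\delta}(x)\subset B_1$, then $v(x)+w(x)<\mu$, and likewise with $u$ and $v$ exchanged;

b) $w\le\delta^3$ in $B_{3/4}$;

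c) $\min\{u,v\}\le\tau\delta$ in $B_{3/4}$.
\end{lem}

\begin{proof}
a) By \eqref{ineq} we can apply \eqref{decay} to $v+w$ with $L=c\tau\delta\eps^{-2}$ and $r=\tau\delta$. The claim follows since $Lr\ge c\tau^2/\eps$.

b) By a), both $w$ and $\min\{u,v\}$ are less than $\mu$ in $B_{7/8}\cap\{|x_n|\ge3\delta\}$. Since $\triangle w\ge-w$, we have $w(x)\le C\fint_{B_r(x)}w$. We take $r=K\delta$ with $K$ large and universal, and find
$$w(x)\le C\mu+\frac12\sup_{B_{K\delta}(x)}w\qquad\mbox{if }B_{K\delta}(x)\subset B_{7/8}.$$
By iteration, $w\le2C\mu+2^{-c/\delta}\le\delta^3$ in $B_{3/4}$.

c) Suppose that along a sequence with $\delta\to0$ there are points $x_0\in B_{3/4}$ where $u,v>\tau\delta$. Then $|x_0\cdot e_n|\le3\delta$, so $u,v,w\le5\delta$ in $B_\delta(x_0)$. The functions
$$\delta^{-1}\,\bu(x_0+\eps^2\delta^{-1}x)$$
are bounded by $5$ in balls of radius $\delta^2/\eps^2\to\infty$. They solve \eqref{sys} with $\beta=1$ and with reaction terms that tend to $0$. A subsequence converges locally uniformly, and the first two components of the limit are bounded and satisfy
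$$\triangle\hat u\ge\hat u\hat v^2,\qquad\triangle\hat v\ge0\quad\mbox{in }\R^n,\qquad\hat u(0),\,\hat v(0)\ge\tau.$$
The averages over $B_R$ of a bounded subharmonic function tend to its supremum as $R\to\infty$. Hence $\fint_{B_R}|\hat u-\sup\hat u|\to0$, the same holds for $\hat v$, and
$$\lim_{R\to\infty}\fint_{B_R}\hat u\hat v^2\ge\tau^3.$$
On the other hand, testing the inequality for $\hat u$ with a cutoff function shows that this average is $O(R^{-2})$, a contradiction.
\end{proof}

Part c) says that, as $\delta\to0$,
\begin{equation}\label{uh}
u=h^++o(\delta),\qquad v=h^-+o(\delta)\qquad\mbox{uniformly in }B_{3/4}.
\end{equation}

\begin{lem}[Comparison]\label{comp}
Let $\varphi$ and $B$ be as in \eqref{test}, and let $\tau\in(0,\frac14)$. Assume that \eqref{flat} holds and that $\tilde h\ge\varphi+\tau$ in the $\tau$-neighborhood of $\p B$. If $\delta$ is small, then $\tilde h\ge\varphi-C\delta$ in $B$. The constants depend also on $\varphi$ and $\tau$.
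\end{lem}

\begin{proof}
Choose $\theta_0>0$ such that $\varphi-\theta_0+\tau\le-1$ in $B_1$, and consider the barriers of Lemma \ref{bar}. We will show that for all $\theta\in[0,\theta_0]$
\begin{equation}\label{ord}
u>\underline u-\mu,\qquad v<\overline v+\mu,\qquad w<\overline w+\mu
\end{equation}
in $B$. For $\theta=0$ this gives $h\ge\psi-C\delta^2$ by \eqref{b2}, which is the conclusion.

\smallskip

{\it Step 1:} The inequalities \eqref{ord} hold at $x\in B$ if $h\ge\psi+\tau\delta$ in $B_{\tau\delta/4}(x)$.

Assume first that $\psi(x)\ge-\tau\delta/4$. Since $|\nabla\psi|\le2$, we have $u\ge h\ge\tau\delta/4$ in $B_{\tau\delta/4}(x)$, and so $v(x)+w(x)<\mu$ by Lemma \ref{seg}. Moreover $u(x)\ge\psi^+(x)+\frac34\tau\delta>\underline u(x)$.

Assume next that $\psi(x)<-\tau\delta/4$. Then $d(x)\le-c\delta$ by \eqref{b2}. From \eqref{X}, \eqref{U} and $\delta\ge\sqrt\eps$ we obtain at $x$
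$$\underline u\le Ce^{-c\delta/\eps}<\mu,\qquad\overline w\ge c\delta^2>w.$$
By \eqref{uh} we also have $v\le\psi^--\tau\delta/4+o(\delta)<\overline v$ at $x$.

\smallskip

{\it Step 2:} By Step 1, \eqref{ord} holds on $\p B$ for all $\theta$, and in the whole of $B$ for $\theta=\theta_0$. Suppose that it fails for some $\theta$, and take the largest such value. Then the non-strict inequalities hold in $B$, and one of them is an equality at an interior point. We compute at this point, using \eqref{ineq} and $\beta\mu\le\delta^4$.

If $u=\underline u-\mu$, then
$$\triangle\underline u\le\triangle u\le\big(\beta(\overline v^2+\Lambda\overline w^2)+2\delta^2\big)\,\underline u,$$
which contradicts \eqref{b1}.

If $v=\overline v+\mu$, then
$$(\beta\underline u^2-c\delta)\,\overline v\ge\triangle\overline v\ge\triangle v\ge(\beta\underline u^2-2\delta^2)(\overline v+\mu),$$
and therefore
$$\tfrac12c\delta\,\overline v+\beta\underline u^2\mu\le2\delta^2\mu.$$
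This is impossible, because $\beta\underline u^2\ge c\eps^{-2}$ where $d\ge0$, while $\overline v\ge c\eps$ where $d\le0$.

If $w=\overline w+\mu$, the same computation gives $\frac12c\delta\,\overline w+\beta\Lambda^{-1}\underline u^2\mu\le2\delta^2\mu$. This is impossible too, since $\overline w\ge\delta\eps$ where $d\le0$.
\end{proof}

\subsection{Improvement of flatness}

The next proposition is the counterpart for \eqref{sys} of the improvement of flatness in \cite[Section 4]{SaZ}.

\begin{prop}[Improvement of flatness]\label{imp}
There are universal constants $\rho\in(0,\frac14)$ and $\delta_*>0$ such that if \eqref{flat} holds with $\delta\le\delta_*$ and $h(0)=0$, then
$$F(\xi\cdot x,B_\rho)\le\frac\rho2\,\delta\qquad\mbox{for some $\xi\in\R^n$ with }|\xi-e_n|\le C\delta.$$
\end{prop}

\begin{proof}
It suffices to prove the conclusion along a subsequence of an arbitrary sequence of solutions with $\delta=\delta_k\to0$, with $\rho$ and $C$ depending only on $n$.

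By Lemma \ref{seg} a), $\triangle h=O(\delta^2)$ on compact subsets of $B_1\setminus\{x_n=0\}$. After passing to a subsequence, $\tilde h_k$ converges locally uniformly in this set to a harmonic function. Following \cite{BP} we introduce the half-relaxed limits
$$h_*(x)=\liminf_{k\to\infty,\ y\to x}\tilde h_k(y),\qquad h^*(x)=\limsup_{k\to\infty,\ y\to x}\tilde h_k(y).$$
They are lower and upper semicontinuous respectively. Away from $\{x_n=0\}$ they coincide and are harmonic.

\smallskip

{\it Claim:} $h_*$ is superharmonic in $B_{1/2}$.

\smallskip

Otherwise there is a quadratic polynomial $P$ with $\triangle P>0$ such that $h_*-P$ has a strict local minimum in $B_{1/2}$. Let $\varphi=P+\eta|x_n|$. For small $\eta>0$ the function $h_*-\varphi$ has a local minimum at a nearby point $\bar x$. After subtracting a small multiple of $|x-\bar x|^2$ from $P$ and adding a constant, we may assume that this minimum is strict and equal to $0$. Let $B$ be a closed ball centered at $\bar x$, so small that $h_*>\varphi$ on $\p B$ and that \eqref{test} holds with $q=P_{x_n}(\bar x)$. There is $\tau>0$ such that $\tilde h_k\ge\varphi+2\tau$ in the $\tau$-neighborhood of $\p B$ for all large $k$. Lemma \ref{comp}, applied to $\varphi+\tau$, gives $h_*(\bar x)\ge\varphi(\bar x)+\tau$. This contradiction proves the claim.

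\smallskip

Exchanging $u$ with $v$ and $x_n$ with $-x_n$, we see that $h^*$ is subharmonic. Since $h_*=h^*$ almost everywhere,
$$h^*(x)\le\fint_{B_r(x)}h^*=\fint_{B_r(x)}h_*\le h_*(x).$$
Thus $h_*=h^*$ is harmonic in $B_{1/2}$, and $\tilde h_k$ converges to it locally uniformly. As $|h_*|\le1$ and $h_*(0)=0$, the vector $p=\nabla h_*(0)$ satisfies $|p|\le C$, and $|h_*-p\cdot x|\le\rho/4$ in $B_\rho$ for some small $\rho(n)$. The conclusion follows for large $k$, with $\xi=e_n+\delta p$, from \eqref{uh} and Lemma \ref{seg} b).
\end{proof}

\begin{cor}\label{iter}
Let $\bu$ be $\delta$-flat with $\delta$ small, and let $x_0\in\Gamma\cap B_{3/4}$ and $r\in[\eps,\frac14]$. Then
\begin{equation}\label{it1}
F\big(e_n\cdot(x-x_0),B_r(x_0)\big)\le Cr\big(\sqrt\delta+\sqrt{\eps/r}\,\big).
\end{equation}
Moreover, for a universal $\alpha>0$ and some $\xi$ with $|\xi-e_n|\le\frac12$,
\begin{equation}\label{it2}
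F\big(\xi\cdot(x-x_0),B_r(x_0)\big)\le Cr\big(r^\alpha+\sqrt{\eps/r}\,\big).
\end{equation}
\end{cor}

\begin{proof}
Let $K$ be a large universal constant, and set
$$r_j=\frac{\rho^j}4,\qquad\omega_j=\max\Big\{2^{-j}\sqrt\delta,\ 2\sqrt{\eps/r_j}\Big\}.$$
We consider the indices with $r_j\ge K\eps$. For them the sum
$$\sum_{i\le j}\omega_i\le2\sqrt\delta+4\sqrt{\eps/r_j}$$
is as small as we wish. We claim that there are vectors $\xi_j$ with $\xi_0=e_n$ and
$$F\big(\xi_j\cdot(x-x_0),B_{r_j}(x_0)\big)\le\omega_jr_j,\qquad|\xi_{j+1}-\xi_j|\le C\omega_j.$$
The case $j=0$ holds because $|x_0\cdot e_n|\le\delta$. Given $\xi_0,\dots,\xi_j$, we have $|\xi_j-e_n|\le\frac12$. The rescaling \eqref{resc} with $r=r_j$ and $aOe_n=\xi_j$ satisfies \eqref{flat} with $\omega_j/a$ in place of $\delta$. Since $\omega_j/2\le\omega_{j+1}$, Proposition \ref{imp} provides $\xi_{j+1}$.

Now take the largest $j$ with $r_j\ge\max\{r,K\eps\}$. Then $r\le r_j\le Cr$, and both estimates follow, with $\xi=\xi_j$ and $\rho^\alpha=\frac12$.
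\end{proof}

\subsection{Approximation by the one-dimensional solution}

By \eqref{U}, $H_\eps$ is an odd diffeomorphism of $\R$. Hence we can write in a unique way
\begin{equation}\label{sz}
u=U_\eps(s)+\zeta,\qquad v=V_\eps(s)+\zeta,\qquad s:=H_\eps^{-1}(h),
\end{equation}
and then $\Gamma=\{s=0\}$. We measure $\zeta$ with the weight
$$M(t):=\sqrt\beta\,\big(U_\eps(t)+V_\eps(t)\big)\ge c/\eps.$$

\begin{prop}\label{close}
For each $\kappa>0$ there is $\delta(\kappa)>0$, depending only on $\kappa,n,N,\Lambda$, such that every $\delta$-flat solution with $\delta\le\delta(\kappa)$ satisfies
\begin{equation}\label{kap}
|\nabla s-e_n|+|\nabla\zeta|+M(s)|\zeta|\le\kappa\qquad\mbox{in }B_{1/2}.
\end{equation}
\end{prop}

\begin{proof}
Take $\delta_k$-flat solutions with $\delta_k\to0$, and points $x^k\in B_{1/2}$. We show that the left side of \eqref{kap} at $x^k$ tends to $0$ along a subsequence. This quantity is invariant under \eqref{resc} when $a=1$ and $O$ is the identity. By flatness there is a point $y^k\in\Gamma\cap\{|x_n|\le\delta_k\}$ on the vertical line through $x^k$. Let $r_k=|x^k-y^k|$.

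\smallskip

{\it Case 1:} $r_k/\eps_k$ is bounded. We rescale by $\eps_k$ around $y^k$. By \eqref{it1} and interior estimates, a subsequence converges in $C^1_{loc}(\R^n)$ to a solution of \eqref{sys} with $\beta=1$ and $g=0$, for which
\begin{equation}\label{sq}
h(0)=0,\qquad F(x_n,B_R)\le C\sqrt R\quad\mbox{for all }R\ge1.
\end{equation}
The rescaling of this limit by a large $R$ satisfies \eqref{flat} with $\delta=CR^{-1/2}$. Lemma \ref{seg} b) gives $w\le CR^{-1/2}$ in $B_{3R/4}$, hence $w\equiv0$. The components $u,v$ are nontrivial, and so they are positive by the strong maximum principle. Theorem \ref{1D} applies, and \eqref{sq} forces $\lambda=1$, $\nu=e_n$, $t_0=0$. This means that the rescalings of $s$ and $\zeta$ converge in $C^1_{loc}$ to $x_n$ and $0$, as required.

\smallskip

{\it Case 2:} $r_k/\eps_k\to\infty$. By symmetry we may assume that $x^k=y^k+r_ke_n$. We rescale by $r_k$ around $y^k$, so that $\hat\eps=\eps_k/r_k\to0$. Then $\hat\bu\to(x_n,0,\dots,0)$ uniformly in $B_{1/2}(e_n)$. This follows from \eqref{it1} if $r_k\le\frac18$, and from the flatness in $B_1$ otherwise. By \eqref{decay},
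$$\hat v+\hat w\le Ce^{-c/\hat\eps}\qquad\mbox{in }B_{1/4}(e_n).$$
Hence $\triangle\hat u$ and $\triangle\hat v$ tend to $0$ uniformly in this ball, so $\nabla\hat u(e_n)\to e_n$ and $\nabla\hat v(e_n)\to0$. At the point $e_n$ we have $\hat s\to1$, and therefore $H_{\hat\eps}'(\hat s)\to1$ and $V_{\hat\eps}'(\hat s)\to0$. Using $\hat\zeta=\hat v-V_{\hat\eps}(\hat s)$ we obtain at this point
$$\nabla\hat s\to e_n,\qquad\nabla\hat\zeta\to0,\qquad\hat M(\hat s)|\hat\zeta|\le C\hat\eps^{-2}e^{-c/\hat\eps}\to0.$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{GT} part a)]
We use \eqref{kap} with a small universal $\kappa$. In $B_{1/2}$ we get $h_{x_n}=H_\eps'(s)s_{x_n}\ge c$, and also $|\zeta|\le C\kappa\eps$, which gives $u+v\ge c\eps$. Then $\triangle w\ge c\eps^{-2}w$ by \eqref{ineq}, and the bound for $w$ follows from \eqref{decay}.
\end{proof}

The same choice of $\kappa$ shows that $\Gamma\cap\cC_{1/4}$ is the graph of a smooth function $\gamma$, and that
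\begin{equation}\label{lip}
|\gamma|\le\delta,\qquad|\nabla\gamma|\le1\qquad\mbox{in }B'_{1/4}.
\end{equation}

\section{Higher regularity of the interface}

Here we prove Theorem \ref{GT} part b). The main step is the following version of it, in which the flatness is allowed to depend on the number of derivatives.

\begin{prop}\label{high}
For each $m\ge1$ there is $\bar\delta_m\in(0,\delta_0]$, depending on $m,n,N,\Lambda$ and $(K_k)$, such that every $\delta$-flat solution with $\delta\le\bar\delta_m$ satisfies $\|\gamma\|_{C^m(B'_{1/8})}\le C_m\delta$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{GT} part b)]
Fix $m$. We may assume that $\delta>\bar\delta_m$, and then it suffices to bound $\|\gamma\|_{C^m}$ by a constant $C_m$. Let $x_0\in\Gamma\cap\cC_{1/8}$. By \eqref{it2} there are small $r$ and $\bar\eps$, determined by $\bar\delta_m$, such that for $\eps\le\bar\eps$ the rescaling \eqref{resc} with $aOe_n=\xi$ is $\bar\delta_m$-flat. The constants $K_k$ are unchanged, since $\|\hat g\|_{C^k}\le r^2K_k\delta$.

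By Proposition \ref{high}, near $x_0$ the set $\Gamma$ is a graph in the direction $\xi$ with $C^m$ norm at most $C_m$. By \eqref{lip} its normal makes an angle of at most $\pi/4$ with $e_n$. The implicit function theorem now bounds the derivatives of $\gamma$ at $x_0'$ up to order $m$.

If instead $\eps>\bar\eps$, then $\beta\le C_m$. Interior estimates give $\|h\|_{C^m(B_{1/2})}\le C_m$, and we conclude by using $h_{x_n}\ge c$.
\end{proof}

It remains to prove Proposition \ref{high}. From now on $\bu$ is $\delta$-flat with $\delta\le\min\{\delta_0,\delta(\kappa)\}$, where $\kappa$ is small and will be chosen at the end.

First we eliminate the components $u_j$ with $j\ge3$. For $x_0\in B_{2/5}$, the function $\bu(x_0+\eps^2x)$ is a bounded solution of a system \eqref{sys} with $\beta=1$, so it is bounded in every $C^k(B_1)$. Each of its components solves a linear equation with a coefficient that is bounded in every $C^k(B_1)$. Together with part a) of Theorem \ref{GT} this gives
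$$|D^ku_j|\le C_k\,\eps^{-2k}e^{-c/\eps}\qquad\mbox{in }B_{2/5},\quad j\ge3.$$
We regard these components as given functions of $x$. Since $\eps\le\delta$, we find that in $B_{2/5}$
\begin{equation}\label{two}
\triangle u=\beta uv^2+f_1(x,u,v),\qquad\triangle v=\beta vu^2+f_2(x,u,v),
\end{equation}
where $\|f_i\|_{C^k(B_{2/5}\times[0,2]^2)}\le C_k\delta$ for all $k$.

\subsection{The hodograph transform}

By flatness and \eqref{U} we have $|s-x_n|+|\zeta|\le C\delta$. In view of \eqref{kap}, the map $x\mapsto y=(x',s(x))$ is a diffeomorphism of $\cC_{1/4}$ onto a set containing $\cC_{1/5}$. We write its inverse as $x=(y',y_n+\sigma(y))$, and we view $\zeta$ as a function of $y$. Then \eqref{sz} becomes
\begin{equation}\label{hod}
u(y',y_n+\sigma)=U_\eps(y_n)+\zeta,\qquad v(y',y_n+\sigma)=V_\eps(y_n)+\zeta,
\end{equation}
and $\gamma(y')=\sigma(y',0)$. The new unknown is $z=(\sigma,\zeta)$, and we set
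$$\cD z:=(\nabla\sigma,\nabla\zeta,Z),\qquad Z:=M(y_n)\,\zeta.$$
The operator $\cD$ commutes with derivatives in $y'$, and
\begin{equation}\label{small}
|z|\le C\delta,\qquad|\cD z|\le C\kappa\le\tfrac12\qquad\mbox{in }\cC_{1/5}.
\end{equation}

Differentiating \eqref{hod}, and writing $\sigma_n,\zeta_n$ for the derivatives in $y_n$, we find
$$u_{x_n}=A_1:=\frac{U_\eps'+\zeta_n}{1+\sigma_n},\qquad v_{x_n}=A_2:=\frac{V_\eps'+\zeta_n}{1+\sigma_n},$$
$$\nabla_{x'}u=\nabla'\zeta-A_1\nabla'\sigma,\qquad\nabla_{x'}v=\nabla'\zeta-A_2\nabla'\sigma.$$
We also have
$$\sqrt\beta\,uv=b_0+Z+b_1Z^2,\qquad b_0:=(UV)(y_n/\eps),\quad b_1:=(U+V)^{-2}(y_n/\eps).$$
Therefore, on corresponding domains,
\begin{equation}\label{en}
\frac12\int|\nabla u|^2+|\nabla v|^2+\beta u^2v^2\,dx=\int\cL(y_n,\cD z)\,dy,
\end{equation}
where
$$\cL=\frac{1+\sigma_n}2\Big[\sum_{i=1}^2\big(A_i^2+|\nabla'\zeta-A_i\nabla'\sigma|^2\big)+(b_0+Z+b_1Z^2)^2\Big].$$
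The parameter $\beta$ enters $\cL$ only through the bounded functions $U_\eps',V_\eps',b_0,b_1$ of $y_n$. Consequently, for $|p|\le\frac12$, {\it all derivatives of $\cL(y_n,p)$ in $p$ are bounded independently of $\beta$.}

Let $\dot z=(\dot\sigma,\dot\zeta)\in C_0^\infty(\cC_{1/5};\R^2)$. For small $t$, the function $z+t\dot z$ defines through \eqref{hod} a compactly supported perturbation of $(u,v)$. Its derivative at $t=0$ is $(\dot\zeta-A_1\dot\sigma,\ \dot\zeta-A_2\dot\sigma)$. We differentiate \eqref{en} and use \eqref{two} to obtain
\begin{equation}\label{weak}
\int\cL_p(y_n,\cD z)\cdot\cD\dot z\,dy=\int G(y,z,\cD z)\cdot\dot z\,dy,
\end{equation}
with
$$G=(1+\sigma_n)\,(A_1f_1+A_2f_2,\ -f_1-f_2).$$
Here the $f_i$ are evaluated at $(y',\,y_n+\sigma,\,U_\eps+\zeta,\,V_\eps+\zeta)$. Thus $G$ and its derivatives up to order $k$ in the variables $(y',z,p)$ are bounded by $C_k\delta$ along our solution.

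The function $z=0$ corresponds to the exact solution $(U_\eps,V_\eps)$, so it satisfies \eqref{weak} with $G=0$. Subtracting, we arrive at
\begin{equation}\label{lin}
\cQ(z,\dot z)=\int G\cdot\dot z-R(y_n,\cD z)\cdot\cD\dot z\,dy,
\end{equation}
where
$$\cQ(z,\dot z):=\int\cL_{pp}(y_n,0)\,\cD z\cdot\cD\dot z\,dy,\qquad R(t,p):=\cL_p(t,p)-\cL_p(t,0)-\cL_{pp}(t,0)\,p.$$

\subsection{Tangential estimates}

In the original variables the second variation at the one-dimensional solution has the translation mode $(U',V')$ in its kernel. In the new variables this mode is a constant, and the second variation controls all of $\cD z$.

\begin{lem}[Coercivity]\label{coer}
There is $c>0$, independent of $\beta$, such that
$$\cQ(z,z)\ge c\int|\cD z|^2\,dy\qquad\mbox{for all }z=(\sigma,\zeta)\in C_0^\infty(\R^n;\R^2).$$
\end{lem}

\begin{proof}
By scaling we may take $\eps=1$, so that $Z=(U+V)\zeta$. Expanding $\cL$ to second order we get
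\begin{equation}\label{Q1}
\begin{split}
\cQ(z,z)=\int&|\nabla\zeta-U'\nabla\sigma|^2+|\nabla\zeta-V'\nabla\sigma|^2\\
&+Z^2+2UV\zeta^2+2UVZ\sigma_n\,dy.
\end{split}
\end{equation}
Since $U',V'$ are bounded and $U'-V'\ge c$, the first two terms control $|\nabla\sigma|^2+|\nabla\zeta|^2$. By \eqref{X} we have $(UVZ)^2\le C\,UV\zeta^2$. Young's inequality then gives
\begin{equation}\label{Q2}
\cQ(z,z)\ge c\int|\cD z|^2\,dy-C\int UV\zeta^2\,dy.
\end{equation}

To bound the last integral we use the monotonicity of the profile, as in the usual proof of its stability. An integration by parts gives
$$0\le\int\Big|\nabla\zeta-U'\nabla\sigma-\frac{U''}{U'}\zeta\,e_n\Big|^2dy=\int|\nabla\zeta-U'\nabla\sigma|^2+2U''\zeta\sigma_n+\frac{U'''}{U'}\zeta^2\,dy,$$
and the same holds for $V$. From the equations,
$$U''+V''=UV(U+V),\qquad\frac{U'''}{U'}+\frac{V'''}{V'}=U^2+V^2+2UV\Big(\frac{V'}{U'}+\frac{U'}{V'}\Big).$$
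The last bracket is at most $-2$, because $U'V'<0$. We add the two inequalities and compare with \eqref{Q1}, where $Z^2+2UV\zeta^2=(U^2+V^2+4UV)\zeta^2$. The result is
$$\cQ(z,z)\ge8\int UV\zeta^2\,dy.$$
Together with \eqref{Q2} this proves the lemma.
\end{proof}

We denote by $\p^I$ the derivatives in the $y'$ variables only. We need two standard consequences of the Gagliardo-Nirenberg inequalities (see \cite{M} and \cite[Chapter 13]{T}). For a vector valued function $f$ in $B_r'$ with $r\in[\frac18,\frac16]$,
\begin{equation}\label{moser}
\big\|\,|\p^{I_1}f|\cdots|\p^{I_l}f|\,\big\|_{L^2}\le C_k\|f\|_{L^\infty}^{l-1}\|f\|_{H^k}\qquad\mbox{if }1\le l\le k,\quad\sum|I_i|\le k,
\end{equation}
\begin{equation}\label{interp}
\|f\|_{H^k}\le t\,\|\nabla'f\|_{H^k}+C_k\,t^{-k}\|f\|_{L^2}\qquad\mbox{if }0<t\le1.
\end{equation}

\begin{proof}[Proof of Proposition \ref{high}]
Let $k=m+n$. For $r\in[\frac18,\frac16]$ we set
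$$\|f\|_{k,r}^2:=\sum_{|I|\le k}\int_{\cC_r}|\p^If|^2\,dy,\qquad\Phi(r):=\|\cD z\|_{k,r}.$$
The function $\Phi$ is finite, since $z$ is smooth in $\cC_{1/5}$. By \eqref{small},
\begin{equation}\label{zk}
\|z\|_{k,r}\le C_k(\delta+\Phi(r)).
\end{equation}

\smallskip

{\it Step 1:} We estimate the right side of \eqref{lin}. Along the solution we have $|R|\le C\kappa|\cD z|$ and $|R_p|\le C\kappa$, and the higher derivatives of $R$ in $p$ are bounded. For $1\le|I|\le k$, the chain rule writes $\p^I[R(y_n,\cD z)]$ as a sum of terms
$$\p_p^lR(y_n,\cD z)\,\big[\p^{I_1}\cD z,\dots,\p^{I_l}\cD z\big],\qquad I_1+\dots+I_l=I.$$
No derivative in $y_n$ occurs. We apply \eqref{moser} on each slice $\{y_n=const.\}$. Every term gains a factor $\kappa$, which comes from $R_p$ if $l=1$ and from \eqref{small} if $l\ge2$. We square and integrate in $y_n$. The function $G$ is treated in the same way, with $f=(z,\cD z)$ in \eqref{moser}. Using \eqref{zk} we obtain
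\begin{equation}\label{RG}
\|R\|_{k,r}\le C_k\,\kappa\,\Phi(r),\qquad\|G\|_{k,r}\le C_k\,\delta\,(1+\Phi(r)).
\end{equation}

\smallskip

{\it Step 2:} Let $\frac18\le r<r'\le\frac16$, and let $\chi\in C_0^\infty(\cC_{r'})$ satisfy $0\le\chi\le1$, $\chi=1$ in $\cC_r$ and $|\nabla\chi|\le C/(r'-r)$. For $|I|\le k$ put $z_I=\p^Iz$. We use $\dot z=(-1)^{|I|}\p^I(\chi^2z_I)$ in \eqref{lin}. The coefficients of $\cQ$ do not depend on $y'$, so
$$\cQ(z_I,\chi^2z_I)=\int\p^IG\cdot\chi^2z_I-\p^IR\cdot\cD(\chi^2z_I)\,dy.$$
Since $\cL_{pp}(y_n,0)$ is symmetric and bounded, the product rule gives
$$\big|\cQ(\chi z_I,\chi z_I)-\cQ(z_I,\chi^2z_I)\big|\le C\int|\nabla\chi|^2|z_I|^2\,dy,$$
and also $|\cD(\chi^2z_I)|\le|\cD(\chi z_I)|+|\nabla\chi||z_I|$. We apply Lemma \ref{coer} to $\chi z_I$, use Young's inequality, and sum over $I$. This yields
$$\Phi(r)\le C_k\Big(\|R\|_{k,r'}+\|G\|_{k,r'}+\frac{\|z\|_{k,r'}}{r'-r}\Big).$$

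\smallskip

{\it Step 3:} We bound the first two terms by \eqref{RG}. For the third we use \eqref{interp} on each slice, with $t$ a small multiple of $r'-r$, together with $|z|\le C\delta$. Hence
$$\Phi(r)\le\Big(\frac14+C_k(\kappa+\delta)\Big)\Phi(r')+\frac{C_k\,\delta}{(r'-r)^{k+1}}.$$
The constant $C_k$ is independent of $\kappa$, $\delta$ and $\beta$. We choose $\kappa$, and then $\bar\delta_m\le\delta(\kappa)$, so small that the factor in front of $\Phi(r')$ is at most $\frac12$. The usual iteration over radii \cite[Chapter V, Lemma 3.1]{G} gives
$$\Phi(1/8)\le C_k\delta.$$

By \eqref{zk}, for $|I|\le k$ both $\p^I\sigma$ and its derivative in $y_n$ are bounded by $C_k\delta$ in $L^2(\cC_{1/8})$. Taking traces on $\{y_n=0\}$ we obtain $\|\gamma\|_{H^k(B'_{1/8})}\le C_k\delta$, and the Sobolev embedding ends the proof.
\end{proof}

\section{Convergence near regular points}

We end with the general form of Theorem \ref{Main}. Let $\bu_\beta$, with $\beta\to\infty$, be solutions of \eqref{sys} in a domain $\Omega$ containing the origin. We assume that their reaction terms $g_\beta$ are bounded in $C^k_{loc}(\Omega\times[0,\infty)^N)$ for every $k$, and that $\bu_\beta\to\bu_\infty$ locally uniformly. This covers the Gross-Pitaevskii terms $g_{i,\beta}=\lambda_{i,\beta}-\mu_iu_i^2$ with $\lambda_{i,\beta}$ bounded. About the limit we only require that, for some $a>0$ and some sequence $r\to0$,
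\begin{equation}\label{reg}
r^{-1}\bu_\infty(rx)\to(a\,x_n^+,\ a\,x_n^-,\ 0,\dots,0)\qquad\mbox{uniformly in }B_1.
\end{equation}
After a rigid motion and a relabeling, \eqref{reg} holds at every regular point. Theorem \ref{Main} is therefore a special case of the next result.

\begin{thm}\label{GC}
Assume \eqref{reg}. There is a cylinder around the origin in which, for large $\beta$, the sets $\Gamma_\beta=\{u_{1,\beta}=u_{2,\beta}\}$ are graphs of functions $\gamma_\beta$ that are uniformly bounded in $C^m$ for every $m$. They converge in every $C^m$ to a function whose graph is the set $\{\bu_\infty=0\}$ in this cylinder.
\end{thm}

\begin{proof}
We apply \eqref{resc} at the origin, with the slope $a$ and a fixed small $r$ from the sequence in \eqref{reg}. We can arrange that the rescaled limit satisfies $F(x_n,B_1)\le\delta_0/2$ and that $|\hat g_\beta|\le\delta_0$. Then for large $\beta$ the rescaled solutions are $\delta_0$-flat, with
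$$K_k=\delta_0^{-1}\sup_\beta\|\hat g_\beta\|_{C^k},\qquad k\ge1.$$
We drop the hats. Theorem \ref{GT} gives the functions $\gamma_\beta$ in $B'_{1/8}$ and their bounds.

Any subsequence of $\gamma_\beta$ has a further subsequence which converges in every $C^m$ to some $\gamma_\infty$, and $h_\infty=u_{1,\infty}-u_{2,\infty}$ vanishes on the graph of $\gamma_\infty$. By Theorem \ref{GT} part a), $h_\infty$ is strictly increasing in $x_n$. Hence this graph is the whole zero set of $h_\infty$ in $\cC_{1/8}$, and the full sequence converges.

On $\Gamma_\beta$ we have $s=0$, so \eqref{sz} and \eqref{kap} give $u_{1,\beta}=u_{2,\beta}\le C\eps$ there. The other components tend to $0$ by Theorem \ref{GT} part a). Thus $\bu_\infty$ vanishes on the graph of $\gamma_\infty$, and it vanishes nowhere else in $\cC_{1/8}$ because $h_\infty\ne0$ off the graph.
\end{proof}

\end{document}
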